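\documentclass[a4paper, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\renewcommand\Re{\operatorname{Re}}
\newcommand\tr{\operatorname{tr}}
\newcommand\eps{\varepsilon}
\newcommand\sumst{\sideset{}{^\ast}\sum}
\newcommand\FF{\mathbb{F}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\ff{\mathbf{f}}
\newcommand\ee{\mathbf{e}}

\title[The ternary additive divisor problem]{On the exceptional set in the ternary additive divisor problem}
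\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2010]{Primary 11N37; Secondary 11L05, 11N75, 11T23}
\keywords{divisor function, additive divisor problem, exceptional set, Voronoi summation, Kloosterman sums}

\begin{abstract}
  We show that the conjectured asymptotic formula for \( \sum_{n \leq x} d_3(n) d_k(n+h) \), with all lower order terms and a power saving, holds for all shifts \( h \leq x \) with at most \( O(x^\eta) \) exceptions, for any \( \eta > 0 \).
  The underlying estimate allows an arbitrary sequence in place of \(d_k\).
\end{abstract}

\maketitle

\section{Introduction}

Let \( d_k(n) \) count the ways of writing \(n\) as a product of \(k\) positive integers, and let \( d = d_2 \).
The main open question about additive divisor sums is whether
\begin{equation} \label{eq:conj}
  \sum_{n \leq x} d_l(n) d_k(n+h) = \sum_{q = 1}^\infty c_q(h) \int_1^x \lambda_{l,q}(y) \lambda_{k,q}(y+h) \, dy + O\big( x^{1-\delta} \big)
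\end{equation}
holds for some \( \delta > 0 \).
Here \( c_q(h) \) is the Ramanujan sum, and
\[ \lambda_{k,q}(y) := \operatorname*{Res}_{s=1} \, y^{s-1} \sum_{n=1}^\infty \frac{ d_k(n) e(n/q) }{n^s} \]
is a polynomial in \( \log y \).
Formulas of this kind were put forward by Ivi\'c \cite{Ivi97} and by Conrey and Gonek \cite{CG01} in connection with the sixth and eighth moments of the zeta function.
Both the lower order terms and the size of the error matter for that purpose.

For \( l = 2 \), spectral theory gives \eqref{eq:conj} for every \(k\) and every fixed shift (see \cite{Dra17, Top18}).
For \( k = l = 2 \) it even allows linear forms with large coefficients in the arguments \cite{Top15}.
As soon as \( k, l \geq 3 \), however, \eqref{eq:conj} is not known for a single shift.
Walsh \cite{Wal26} has recently established the leading term for fixed \(h\), with an error which is smaller by a power of \( \log x \).

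More precise results require an average over \(h\).
Baier, Browning, Marasingha and Zhao \cite{BBMZ12} proved \eqref{eq:conj} for \( k = l = 3 \) and almost all \( h \leq H \), provided that \( x^{1/3+\eps} \leq H \leq x^{1-\eps} \).
Matom\"aki, Radziwi{\l}{\l} and Tao \cite{MRT1} reached \( H \geq x^{8/33+\eps} \) for all \(k\) and \(l\), with a saving of an arbitrary power of \( \log x \).
In \cite{MRT2} they obtained the leading term for \(H\) as small as a power of \( \log x \).
If one asks for the number of exceptions among all \( h \leq x \), then Parseval's identity and the classical minor arc bound for \(d_3\) lead at best to about \( x^{1/3} \).
We show that this exponent can be taken arbitrarily small.

\begin{thm} \label{thm:divisor}
  Let \( k \geq 2 \) and \( \eta > 0 \).
  There is \( \delta > 0 \) such that
  \[ \sum_{n \leq x} d_3(n) d_k(n+h) = \sum_{q = 1}^\infty c_q(h) \int_1^x \lambda_{3,q}(y) \lambda_{k,q}(y+h) \, dy + O\big( x^{1-\delta} \big) \]
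  for all but \( O(x^\eta) \) integers \( 1 \leq h \leq x \).
  The number \(\delta\) and the implied constants depend only on \(k\) and \(\eta\).
\end{thm}

In particular, the formula holds for almost all \( h \leq x^\eps \), and for almost all \(h\) in any other set of \( x^\eps \) shifts.
For \( \eta \leq 1 \) the proof gives \( \delta \gg_k \eta^2 \).
We stress that the theorem falls short of \eqref{eq:conj} for an individual shift: the exceptional set may depend on \(x\), and we cannot show that it omits \( h = 1 \).

There is an analogue for the ternary Titchmarsh divisor problem.

\begin{thm} \label{thm:primes}
  Let \( A, \eta > 0 \).
  Then
  \[ \sum_{n \leq x} d_3(n) \Lambda(n+h) = \sum_{q=1}^\infty \frac{ \mu(q) c_q(h) }{ \varphi(q) } \int_1^x \lambda_{3,q}(y) \, dy + O\Big( \frac{x}{ (\log x)^A } \Big) \]
  for all but \( O(x^\eta) \) integers \( 1 \leq h \leq x \).
  The implied constants depend only on \(A\) and \(\eta\).
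\end{thm}

For fixed \(h\), an asymptotic formula with the predicted constant is due to Hu, L\"u, Wang and Wu \cite{HLWW26}.
The point of Theorem \ref{thm:primes} is the strength of the error term together with the size of the exceptional set.

Neither theorem needs much information about the second factor.
For \( Z \geq 1 \) we define
\[ d_3^\sharp(n) := \sum_{q \leq Z} c_q(n) \lambda_{3,q}(n), \]
and we deduce both results from the following estimate.

\begin{thm} \label{thm:general}
  Let \( 0 < \eta \leq 1 \), \( 0 < \sigma \leq 1/10 \) and \( Z = x^\sigma \).
  There is \( \delta = \delta(\eta, \sigma) > 0 \) such that for every set \( \cH \subset [-x, x] \) of at least \( x^\eta \) integers and every \( b \in \ell^2(\ZZ) \),
  \[ \sum_{h \in \cH} \Big| \sum_{n \leq x} \big( d_3(n) - d_3^\sharp(n) \big) b(n+h) \Big| \ll_{\eta, \sigma} |\cH| \, x^{\frac12 - \delta} \, \|b\|_2. \]
\end{thm}

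Related averages have been studied for cusp forms.
Pal and Pal \cite{PP25} obtain a power saving in a \( \mathrm{GL}(3) \times \mathrm{GL}(3) \) sum averaged over \( h \leq H \) when \( H \geq x^{1/6+\eps} \), and Leung \cite{Leu22} treats \( \mathrm{GL}(3) \times \mathrm{GL}(2) \) sums over arbitrary sets of shifts.
Our argument does not cover cusp forms, since at one point it needs the bound \( x^{2/3+\eps} \) for additive twists of \(d_3\).

Let us outline the proof.
We have to show that the exponential sum \( S(\alpha) \) of \(d_3\), with its major arcs removed, has little \(L^2\)-mass where a trigonometric polynomial \( P(\alpha) \) with frequencies in \(\cH\) is large.
For \( q \approx x^{1/2} \), Voronoi summation expresses the \(q\) values \( S(a/q) \) through a dual sum of about \(q\) terms.
This transformation is essentially unitary, so a single modulus gives no saving.

We therefore consider many moduli \( q = \ell r \) at once, with \(r\) fixed and \(\ell\) a small prime.
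Factorable moduli were used by Munshi \cite{Mun13} for \( \mathrm{GL}(3) \times \mathrm{GL}(2) \) sums, by way of Jutila's circle method.
The error term of that method is too large for us.
Instead we use Young's large sieve for rationals \cite{You22} to show that very few \(\alpha\) are badly approximated by such fractions.

Next we replace \( |P|^2 \) by the sum of its translates by multiples of \( 1/\ell \).
This costs a factor \(\ell\), and it is the reason why we need more than one shift.
What remains is a quadratic form attached to a sum of \( r \times r \) matrices whose entries are Kloosterman sums.
The key input, Theorem \ref{thm:trace}, is that long products of these matrices have bounded trace.
It follows that the quadratic form has very few large eigenvalues.
On the other hand, the same form is evaluated at many vectors, which are almost orthogonal on average over \(r\), and so most of them must give a small value.
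The principle of playing a trace bound against a multiplicity is that of Sarnak and Xue \cite{SX91}.

\section{Preliminaries}

The letter \(\eps\) denotes a sufficiently small positive number, whose value may change from line to line, and \(x\) is always large.
An asterisk restricts a sum to invertible residue classes.
We write \( e(z) = e^{2\pi i z} \), and we use Weil's bound for Kloosterman sums in the form
\[ S(m, n; c) := \sumst_{a \bmod c} e\Big( \frac{ma + n\bar a}{c} \Big), \qquad |S(m,n;c)| \leq d(c) (m,n,c)^{\frac12} c^{\frac12}. \]
We fix a smooth function \(w\), supported in \( [1/2, 2] \), such that \( \sum_{i \in \ZZ} w(y/2^i) = 1 \) for \( y > 0 \).

\subsection{The Voronoi summation formula}

For \( (a,q) = 1 \) let \( E_k(s, a/q) \) be the Dirichlet series with coefficients \( d_k(n) e(an/q) \).
Sorting the terms by \( f = (n,q) \), we get
\[ E_k\Big( s, \frac aq \Big) = \sum_{f \mid q} \frac{ f^{-s} }{ \varphi(q/f) } \sum_{\chi \bmod q/f} \tau(\bar\chi) \chi(a) \sum_{n=1}^\infty \frac{ d_k(fn) \chi(n) }{n^s}. \]
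The inner series is \( L(s,\chi)^k \) times a finite Euler product, which is \( O( d(q)^C ) \) for \( \Re s \geq 1/2 \), where \( C = C(k) \).
Only principal characters contribute to the pole at \( s = 1 \), so the polar part does not depend on \(a\).
Cauchy's formula on a circle of radius \( (2\log 3qy)^{-1} \) gives
\begin{equation} \label{eq:lambda}
  y^j \lambda_{k,q}^{(j)}(y) \ll_{j,k} d(q)^C q^{-1} (\log 3qy)^{k-1} \qquad (y \geq 1).
\end{equation}
By Perron's formula and the convexity bound, there are \( c, C > 0 \) depending on \(k\) such that
\begin{equation} \label{eq:perron}
  \sum_{n \leq y} d_k(n) e\Big( \frac{an}q \Big) = \int_0^y \lambda_{k,q}(u) \, du + O\big( q^C y^{1-c} \big).
\end{equation}

The Voronoi formula for \(d_3\) (see \cite{Ivi97}, and \cite{Li14, KZ16} for the explicit form used here) amounts to the functional equation
\begin{equation} \label{eq:FE}
  E_3\Big( s, \frac aq \Big) = q^{1-3s} \sum_\pm G_\pm(s) \sum_{n \mid q} n^{2s-1} \sum_{m=1}^\infty \frac{ A(n,m) }{ m^{1-s} } S\Big( \pm \bar a, m; \frac qn \Big) \qquad (\Re s < 0).
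\end{equation}
The coefficients satisfy \( A(n,m) \ll (nm)^\eps \) and do not depend on \(a\) or \(q\).
The gamma factors \( G_\pm(s) \) are holomorphic for \( \Re s < 1 \), and they are \( O( (1+|s|)^{3/2 - 3\Re s} ) \) in vertical strips contained in \( \Re s \leq 1/2 \).

Set
\[ S(\alpha) := \sum_n d_3(n) w\Big( \frac nx \Big) e(n\alpha), \qquad M_q(\beta) := \int_0^\infty \lambda_{3,q}(y) w\Big( \frac yx \Big) e(\beta y) \, dy. \]
By \eqref{eq:lambda} and partial integration we have, for \( q \leq x \) and any \( A \geq 0 \),
\begin{equation} \label{eq:Mq}
  M_q(\beta) \ll x^{1+\eps} q^{-1} ( 1 + x|\beta| )^{-A}.
\end{equation}
Given \( 1 \leq U \leq x \) and \( 0 < N \leq x^{10} \), we put \( U_1 := x^\eps U \) and
\[ I_\nu(\theta) := \big( e^{(\nu+\theta)/U_1}, \, e^{(\nu+\theta+1)/U_1} \big] \qquad (\nu \in \ZZ, \ 0 \leq \theta \leq 1). \]
For \( n \mid q \) we define
\[ \cB(a,q;n,\theta) := \frac1q \sum_{\nu \in \ZZ} \bigg| \sum_{ \substack{ m \in I_\nu(\theta) \\ mn^2 \leq N } } \frac{ A(n,m) }{ m^{1/2} } S\Big( \bar a, m; \frac qn \Big) \bigg|^2. \]

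\begin{lemma} \label{lem:voronoi}
  If \( (a,q) = 1 \), \( q \leq x \) and \( N \geq x^{\eps-1} (qU)^3 \), then
  \[ \int_{|\beta| \leq U/x} \Big| S\Big( \frac aq + \beta \Big) - M_q(\beta) \Big|^2 d\beta \ll x^\eps U \sum_\pm \sum_{n \mid q} \int_0^1 \cB(\pm a, q; n, \theta) \, d\theta + x^{-100}. \]
\end{lemma}

\begin{proof}
  For \( |\beta| \leq U/x \), the Mellin transform of \( w(y/x) e(\beta y) \) is \( O( x^{\Re s} (1 + |s|/U)^{-A} ) \) for every \(A\).
  We apply Mellin inversion, move the contour past the pole at \( s = 1 \), whose residue is \( M_q(\beta) \), and insert \eqref{eq:FE}.
  Moving the contour far to the left shows that the terms with \( mn^2 > N \) are negligible.
  Let \( E^\ast(s) \) be the sum of the other terms in \eqref{eq:FE}.
  For these we move to \( \Re s = 1/2 \), where the range \( |t| > U_1 \) is negligible.
  Thus, up to \( O(x^{-100}) \),
  \[ S\Big( \frac aq + \beta \Big) - M_q(\beta) = \int_0^\infty w\Big( \frac yx \Big) e(\beta y) \bigg( \frac1{2\pi} \int_{-U_1}^{U_1} E^\ast\big( \tfrac12 + it \big) y^{-\frac12 + it} \, dt \bigg) dy. \]
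  By Plancherel's theorem for the Fourier and the Mellin transform, the square of the right hand side has integral \( O\big( \int_{-U_1}^{U_1} |E^\ast(\frac12+it)|^2 dt \big) \).
  It remains to apply Cauchy--Schwarz to the sum over \(n\), followed by Gallagher's inequality \cite[Theorem 1]{Gal70},
  \[ \int_{-U_1}^{U_1} \Big| \sum_m \gamma_m m^{it} \Big|^2 dt \ll U_1 \int_0^1 \sum_\nu \Big| \sum_{m \in I_\nu(\theta)} \gamma_m \Big|^2 d\theta. \qedhere \]
\end{proof}

\subsection{Large sieve inequalities}

The first inequality will be used to discard sparse sets of moduli.

\begin{lemma} \label{lem:trivial}
  For \( X \leq x \) and positive integers \(f\), \(n\) with least common multiple \( [f,n] \),
  \[ \sum_{ \substack{ q \leq X \\ [f,n] \mid q } } \ \sumst_{a \bmod q} \cB(a,q;n,\theta) \ll x^\eps \Big( \frac{X^2}{ n [f,n] } + \frac{N}{n^2 U} \Big). \]
\end{lemma}

\begin{proof}
  We may assume that \( [f,n] \leq X \).
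  Put \( c = q/n \).
  Each class mod \(c\) has at most \(n\) lifts mod \(q\).
  Opening the Kloosterman sum and using orthogonality mod \(c\), we get
  \[ \sumst_{a \bmod q} \cB(a,q;n,\theta) \leq \sum_\nu \ \sumst_{y \bmod c} \bigg| \sum_{ \substack{ m \in I_\nu(\theta) \\ mn^2 \leq N } } \frac{ A(n,m) }{ m^{1/2} } e\Big( \frac{my}c \Big) \bigg|^2. \]
  As \(q\) varies, the fractions \( y/c \) are spaced by at least \( n[f,n]/X^2 \).
  Each sum over \(m\) has length \( O( 1 + N/(n^2 U) ) \), so the additive large sieve gives the claim.
\end{proof}

The second is the dual form of a theorem of Young \cite[Corollary 1.4]{You22}.

\begin{thm} \label{thm:young}
  Let \( z_\chi \) be complex numbers indexed by the primitive characters of conductor at most \(X_1\).
  Then
  \[ \sum_{ \substack{ q_1, q_2 \leq X_2 \\ (q_1, q_2) = 1 } } \Big| \sum_\chi z_\chi \, \chi(q_1) \overline{\chi(q_2)} \Big|^2 \ll \big( X_1^2 + X_2^2 \big)^{1+\eps} \sum_\chi |z_\chi|^2. \]
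\end{thm}

\subsection{Products of Kloosterman matrices}

Let \(r\) be squarefree.
For \( s, b \in \ZZ/r\ZZ \) define the vector \( \ee_{s,b} \in \mathbb{C}^{\ZZ/r\ZZ} \) by
\[ \ee_{s,b}(z) := r^{-\frac12} e\Big( \frac{ b \, \overline{(z-s)} }{r} \Big) \quad \text{if } (z-s, r) = 1, \]
and by \( \ee_{s,b}(z) := 0 \) otherwise.
We will work with the matrices
\[ V_s(c) := \sumst_{b \bmod r} e\Big( \frac{c \bar b}r \Big) \, \ee_{s,b} \ee_{s,b}^\ast. \]
By Plancherel's theorem they have operator norm at most \(1\).
Their non-zero entries are Kloosterman sums divided by \(r\), so that
\begin{equation} \label{eq:entries}
  |V_s(c)(z,z')| \leq d(r) (c,r)^{\frac12} r^{-\frac12}.
\end{equation}
By the Chinese remainder theorem, \( V_s(c) \) is the tensor product of the corresponding matrices for the primes \( p \mid r \), each formed with a non-trivial additive character \(\psi\) of \( \FF_p \) in place of \( e(\cdot/p) \).

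\begin{thm} \label{thm:trace}
  Let \(p\) be an odd prime, let \(\psi\) be a non-trivial additive character of \( \FF_p \), and let \( \kappa \geq 3 \).
  Let \( s_1, \ldots, s_\kappa \in \FF_p \) and \( c_1, \ldots, c_\kappa \in \FF_p^\times \).
  Assume that each of \(s_1\) and \(s_2\) occurs exactly once among the \(s_i\).
  Then
  \[ \tr\big( V_{s_1}(c_1) \cdots V_{s_\kappa}(c_\kappa) \big) \ll_\kappa 1. \]
\end{thm}

\begin{proof}
  We show that the bound holds on average over \(c_1\) and \(c_2\), and that the associated cohomology sheaves are lisse in these two parameters.
  This way of estimating exponential sums in families goes back to Katz and Laumon \cite{KL85}.

  Let \( y_s(z) := 1/(z-s) \), which is an isomorphism from \( \PP^1 \setminus \{s\} \) to \( \mathbb{A}^1 \).
  For a finite extension \(\FF\) of \( \FF_p \) we compose \(\psi\) with the trace, and we define vectors on \( \PP^1(\FF) \) by
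  \[ \ee_{s,b}(z) = |\FF|^{-\frac12} \psi( b y_s(z) ) \quad (z \neq s), \qquad \ee_{s,b}(s) = 0. \]
  For fixed \(s\) these are orthonormal, so the resulting matrices \( V_s(c) \) again have norm at most \(1\).
  Keeping \( c_3, \ldots, c_\kappa \) and all \(s_i\) fixed, let \( \cT_\FF(c_1, c_2) \) be the trace of their product.
  Adding the point \(\infty\) changes each factor by a matrix of rank at most \(2\) and norm at most \(2\).
  It is therefore enough to prove that \( \cT_{\FF_p}(c_1, c_2) \ll_\kappa 1 \).

  \emph{Step 1: the mean square.}
  If \(B\) is the product of the last \( \kappa - 2 \) matrices, then
  \[ \cT_\FF(c_1, c_2) = \sum_{b_1, b_2 \in \FF^\times} \psi\Big( \frac{c_1}{b_1} + \frac{c_2}{b_2} \Big) \big( \ee_{s_1,b_1}^\ast \ee_{s_2,b_2} \big) \big( \ee_{s_2,b_2}^\ast B \, \ee_{s_1,b_1} \big). \]
  In the variable \( (z-s_1)/(z-s_2) \), the first scalar product is a Kloosterman sum divided by \( |\FF| \), up to a factor of modulus \(1\).
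  Its absolute value is thus at most \( 2|\FF|^{-1/2} \).
  By Bessel's inequality, the squared absolute values of the second one sum to at most \( |\FF| \).
  Hence, by orthogonality,
  \begin{equation} \label{eq:meansquare}
    \sum_{c_1, c_2 \in \FF^\times} |\cT_\FF(c_1, c_2)|^2 \leq 4 |\FF|^2.
  \end{equation}

  \emph{Step 2: local acyclicity.}
  Let \(\cK\) be the \(l\)-adic sheaf on \( \mathbb{A}^1 \) with stalks \( H^1_c( \Gm, \cL_\psi(1/b + ub) ) \), where \(u\) is the coordinate on \( \mathbb{A}^1 \).
  The other cohomology groups vanish.
  On \(\Gm\) this is the Kloosterman sheaf, which is lisse and has unipotent monodromy at \(0\).
  Its monodromy at \(\infty\) is induced from the double cover \( \omega^2 = u \) by the product of \( \cL_\psi(2\omega) \) and a tame character (see \cite[Theorem 4.1.1 and 10.4.5]{Kat88}).

  On \( \Gm^2 \times (\PP^1)^\kappa \), with coordinates \( (c_1, c_2; z_1, \ldots, z_\kappa) \) and with \( z_{\kappa+1} = z_1 \), let
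  \[ \cV_i := \cK\big( c_i ( y_{s_i}(z_i) - y_{s_i}(z_{i+1}) ) \big), \]
  extended by zero where \( z_i = s_i \) or \( z_{i+1} = s_i \).
  Its trace function is \( -|\FF| \, V_{s_i}(c_i)(z_i, z_{i+1}) \).
  We claim that \( \cV := \bigotimes_i \cV_i \) is locally acyclic over \( \Gm^2 \).

  Fix a geometric point and restrict all sheaves to the strict henselization at this point.
  According to the values of \(z_i\) and \(z_{i+1}\) at the point, there are four cases for \( \cV_i \).
  \begin{enumerate}
    \item[(a)] Both are equal to \(s_i\).
      We leave \( \cV_i \) as it is.
    \item[(b)] Exactly one of them is equal to \(s_i\), say \(z_i\).
      Write \( y = y_{s_i}(z_i) \) and \( y' = y_{s_i}(z_{i+1}) \), so that \( 1/y \) vanishes at the point and \(y'\) is regular.
      The double covers \( \omega^2 = c_i(y-y') \) and \( \omega_0^2 = c_i y \) are identified by \( \omega = \omega_0 (1 - y'/y)^{1/2} \).
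      Here \( \omega/\omega_0 \) is a unit and \( \omega - \omega_0 \) is regular.
      By the description of the monodromy at \(\infty\), \( \cV_i \) is isomorphic to the extension by zero of \( \cK( c_i y_{s_i}(z_i) ) \).
      In the same way we get \( \cK( -c_i y_{s_i}(z_{i+1}) ) \) if instead \( z_{i+1} = s_i \).
    \item[(c)] They are distinct, and neither is equal to \(s_i\).
      Then \( \cV_i \) is constant.
    \item[(d)] They are equal to each other but not to \(s_i\).
      As the monodromy at \(0\) is unipotent, \( \cV_i \) lies in the triangulated category generated by the constant sheaf and the constant sheaf on \( \{ z_i = z_{i+1} \} \).
  \end{enumerate}
  Local acyclicity is stable under cones.
  So we may replace each \( \cV_i \) by one of the sheaves just listed, all of which are defined on \( \Gm^2 \times (\PP^1)^\kappa \).

  For \( j = 1, 2 \), say that a variable \(z_i\) has type \(j\) if its value at our point is \(s_j\), and give type \(0\) to the remaining variables.
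  A factor of the form (a) or (b) with index \( j \in \{1,2\} \) involves only \(c_j\) and variables of type \(j\).
  By the hypothesis on \(s_1\) and \(s_2\), a factor of this form with index \( i \geq 3 \) involves only variables of type \(0\).
  The diagonals in (d) connect two variables of the same type.
  Now consider the automorphism of \( \Gm^2 \times (\PP^1)^\kappa \) over \( \Gm^2 \) which, for \( j = 1, 2 \), multiplies \( y_{s_j}(z_i) \) by \(c_j\) for every variable \(z_i\) of type \(j\).
  It preserves these diagonals, and it removes the dependence on \(c_1\) and \(c_2\) from all other factors.
  The tensor product thus becomes a pullback from \( (\PP^1)^\kappa \), and such a sheaf is locally acyclic over \( \Gm^2 \) by \cite[Corollaire 2.16]{Del77}.
  This proves the claim.

  \emph{Step 3: weights.}
  The projection \(\pi\) to \( \Gm^2 \) is proper, so the sheaves \( R^i \pi_\ast \cV \) are lisse \cite[Appendice, 2.4]{Del77}.
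  They are mixed by \cite{Del80}.
  Their stalks are the compactly supported cohomology groups of an exponential sum on an affine variety, where the number and the degrees of all polynomials involved are \( O_\kappa(1) \).
  By \cite[Theorem 12]{Kat01}, their ranks therefore add up to \( O_\kappa(1) \).
  After a Tate twist, the trace formula shows that \( \cT_\FF \) is the trace function of a virtual sheaf \( \sum_j n_j \cA_j \).
  Here the \( \cA_j \) are pairwise non-isomorphic, irreducible, pure and lisse on \( \Gm^2 / \FF_p \), the \(n_j\) are non-zero integers, and \( \sum_j |n_j| \operatorname{rank} \cA_j \ll_\kappa 1 \).
  It suffices to show that all weights are at most \(0\).

  Suppose that the largest weight \(w_0\) is positive, and restrict \(j\), \(j'\) to the sheaves of this weight.
  By Deligne's theorem \cite{Del80}, as \( |\FF| \to \infty \),
  \[ |\FF|^{-2-w_0} \sum_{c_1, c_2 \in \FF^\times} |\cT_\FF(c_1, c_2)|^2 = \sum_{j, j'} n_j n_{j'} \tr\big( \mathrm{Frob}_\FF \mid H^4_c( \cA_j \otimes \cA_{j'}^\vee )(2) \big) + o(1). \]
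  The spaces on the right are the geometric coinvariants of the semisimple sheaves \( \cA_j \otimes \cA_{j'}^\vee \) of weight \(0\).
  The Frobenius of \( \FF_p \) acts on them semisimply, with eigenvalues of modulus \(1\).
  By Schur's lemma, the eigenvalue \(1\) occurs once if \( j = j' \), and not at all otherwise.
  Hence the Ces\`aro mean of the right hand side over the degree \( [\FF : \FF_p] \) tends to \( \sum_j n_j^2 > 0 \).
  But the left hand side tends to \(0\) by \eqref{eq:meansquare}, which is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:divisor}, \ref{thm:primes} and \ref{thm:general}}

Let \( \kappa \geq 10^4 \) be a fixed multiple of \(100\), on which the implied constants may depend.
We use the parameters
\begin{gather*}
  L := x^{49/\kappa}, \qquad H := \lceil L^2 \rceil, \qquad K := L^{3/8}, \qquad T := L^{1/20}, \qquad J := \lceil L^{19/10} \rceil, \\
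  Y := T^{1/(100\kappa)}, \qquad Q_0 := \lfloor Y (x/T)^{1/2} \rfloor, \qquad Q := 4KQ_0, \qquad R := Q/L.
\end{gather*}
Note that \( L \leq x^{1/200} \).
Let \(\cH\) be a set of exactly \(H\) integers, which lies in an interval \( [h_0, h_0 + x/T] \).
We call a trigonometric polynomial \emph{admissible} if it has the form
\[ P(\alpha) = \frac1H \sum_{h \in \cH} \zeta_h e(h\alpha) \qquad \text{with } |\zeta_h| \leq 1. \]
Let \( S^\sharp(\alpha) \) be defined like \( S(\alpha) \), with \( d_3^\sharp \) in place of \(d_3\).
Most of this section is devoted to the following estimate.

\begin{prop} \label{prop:main}
  If \( 1 \leq Z \leq x^{1/4} \) and \(P\) is admissible, then
  \[ \int_0^1 |S(\alpha) - S^\sharp(\alpha)|^2 |P(\alpha)|^2 \, d\alpha \ll x^{1+\eps} \Big( \frac1Y + \frac1Z \Big). \]
\end{prop}

Let us first see how Theorem \ref{thm:general} follows.
Take \( \kappa = 100 \lceil 100/\eta \rceil \), and split the sum over \(n\) by means of the weights \( w(n/X) \), where \( X \leq 2x \) runs over powers of \(2\).
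By \eqref{eq:lambda} and \( |c_q(n)| \leq (q,n) \) we have \( d_3^\sharp(n) \ll x^\eps \).
So the pieces with \( X < x^{1-\eta/4} \) can be bounded by Cauchy--Schwarz.

For each remaining \(X\) we use the parameters above with \(X\) in place of \(x\).
We divide the given set of shifts into blocks of \(H\) elements, each lying in an interval of length \( X/T \), and a remainder of \( O( HTx/X ) = O( x^{\eta/2} ) \) elements.
The remainder is again bounded by Cauchy--Schwarz.
In each block we write the absolute values by means of coefficients \( \zeta_h \) of modulus \(1\).
The contribution of the block is then
\[ H \int_0^1 \Big( \sum_{1 \leq m \leq x} e(-m\beta) \Big) \int_0^1 (S - S^\sharp)(\alpha + \beta) \, P(\alpha) \Big( \sum_m b(m) e(-m\alpha) \Big) d\alpha \, d\beta. \]
Translates of \(P\) are admissible, and the first sum has \(L^1\)-norm \( O(\log x) \).
By Cauchy--Schwarz and Proposition \ref{prop:main}, the expression is \( O\big( H x^{1/2+\eps} (Y^{-1/2} + Z^{-1/2}) \|b\|_2 \big) \).
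This proves Theorem \ref{thm:general}, with \( \delta \gg \min(\eta^2, \sigma) \).

We turn to the proof of Proposition \ref{prop:main}.
Let
\[ \varrho(q) := H^{-2} \, \#\{ h, h' \in \cH : h \neq h', \ q \mid h - h' \}, \]
so that \( \sum_q \varrho(q) \ll x^\eps \).
By orthogonality, every admissible \(P\) satisfies
\begin{equation} \label{eq:Pmean}
  \sum_{a \bmod q} \Big| P\Big( \frac aq + \beta \Big) \Big|^2 \leq \frac qH + q \varrho(q).
\end{equation}
A non-zero difference \( h - h' \) has \( O(1) \) prime factors larger than \(L\).
We can therefore fix a set \(\cL\), containing at least half of the primes in \( (L, 2L] \), such that
\begin{equation} \label{eq:goodprimes}
  \ell \varrho(\ell) \ll \log L \qquad \text{for all } \ell \in \cL.
\end{equation}

\subsection{The Farey dissection}

We divide \( [0,1] \) into the intervals between consecutive Farey fractions \( a_1/q_1 < a_2/q_2 \) of order \(Q_0\).
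Such an interval has length \( 1/(q_1 q_2) \), it is determined by the coprime pair \( (q_1, q_2) \), and \( q_1 + q_2 > Q_0 \).
We call it \emph{major} if \( \min(q_1, q_2) < Q_0/Y \), and \emph{minor} otherwise.
A minor interval has length at most \( 2Y/Q_0^2 \leq T/x \).

By Poisson summation, \( S^\sharp(\alpha) \) is the sum of \( M_q(\alpha - a/q) \) over all reduced fractions \( a/q \) with \( q \leq Z \).
If \( a/q \) is not an endpoint of the interval containing \(\alpha\), then \( |\alpha - a/q| \geq 1/(qQ_0) \geq x^{-3/4} \), and these terms are negligible by \eqref{eq:Mq}.
Thus \( S^\sharp \) is negligible on the minor intervals.
On a major interval, let \( a/q \) be the endpoint with the smaller denominator and write \( \alpha = a/q + \beta \).
Then \( |\beta| \leq 2/(qQ_0) \), and
\[ S(\alpha) - S^\sharp(\alpha) = \big( S(\alpha) - M_q(\beta) \big) + \mathbf{1}_{q > Z} \, M_q(\beta) + O(x^{-100}). \]

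For the first term we use \( |P| \leq 1 \) and restrict to \( X/2 < q \leq X \), where \( X \leq 2Q_0/Y \).
We apply Lemma \ref{lem:voronoi} with \( U = 4x/(XQ_0) \) and \( N = x^{\eps-1} (XU)^3 \ll x^{3/5} \), and then Lemma \ref{lem:trivial} with \( f = 1 \).
This gives the bound \( x^\eps (UX^2 + N) \ll x^{1+\eps}/Y \).
By \eqref{eq:Mq} and \eqref{eq:Pmean}, the second term contributes
\[ \ll x^{1+\eps} \sum_{Z < q \leq Q_0} \frac1q \Big( \frac1H + \varrho(q) \Big) \ll x^{1+\eps} \Big( \frac1H + \frac1Z \Big). \]
It remains to show that the integral of \( |S|^2 |P|^2 \) over the minor intervals is \( O( x^{1+\eps}/Y ) \).

\subsection{Fractions with factorable denominators}

Let \(\cU\) be the set of coprime pairs \( (u,v) \) with \( K < u, v \leq 2K \).
Each of them gives a reduced fraction
\begin{equation} \label{eq:mediant}
  \frac{ u a_1 + v a_2 }{ u q_1 + v q_2 }
\end{equation}
inside our Farey interval.
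These fractions are distinct, and their denominators lie in \( (Q/4, Q] \).
Let \( \mathcal{N}(q_1, q_2) \) be the number of \( \ell \in \cL \) which divide at least one of these denominators, and set
\[ \mathfrak{m} := \sum_{\ell \in \cL} \frac{ |\cU| }{ \ell - 1 } \asymp \frac{K^2}{\log L}. \]
We call a minor interval \emph{regular} if \( \mathcal{N}(q_1, q_2) \geq \mathfrak{m}/2 \), and \emph{irregular} otherwise.

\begin{lemma} \label{lem:irregular}
  The irregular intervals have total length \( O( x^{-0.36} ) \).
\end{lemma}

\begin{proof}
  Since \( 4K^2 < L \), the classes \( -v\bar u \bmod \ell \) with \( (u,v) \in \cU \) are distinct.
  Call their set \( \Omega_\ell \).
  If \( \ell \nmid q_1 q_2 \), then \(\ell\) is counted by \( \mathcal{N}(q_1,q_2) \) exactly when \( q_1 \bar q_2 \in \Omega_\ell \).
  Put
  \[ \Delta_\ell := \mathbf{1}_{ q_1 \bar q_2 \in \Omega_\ell } - \frac{ |\cU| }{\ell-1} \quad \text{if } \ell \nmid q_1 q_2, \qquad \Delta_\ell := 0 \quad \text{otherwise}. \]
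  Expanding into characters mod \(\ell\), we have
  \[ \Delta_\ell = \sum_{\chi \neq \chi_0} z_\chi \, \chi(q_1) \overline{\chi(q_2)}, \qquad \sum_{\chi \neq \chi_0} |z_\chi|^2 \leq \frac{ |\cU| }{\ell-1}. \]
  Let \( g = \kappa/100 \), and let \( \Delta \) be the \(g\)-th elementary symmetric polynomial in the \( \Delta_\ell \).
  It has a similar expansion into primitive characters of conductor at most \( (2L)^g \ll x^{0.49} \leq Q_0 \), with coefficients whose square sum is at most \( \mathfrak{m}^g \).
  By Theorem \ref{thm:young},
  \[ \sum_{ \substack{ q_1, q_2 \leq Q_0 \\ (q_1, q_2) = 1 } } |\Delta|^2 \ll x^\eps Q_0^2 \, \mathfrak{m}^g. \]

  Only \( O(1) \) primes \(\ell\) divide \( q_1 q_2 \).
  For an irregular interval we therefore have \( \sum_\ell \Delta_\ell \leq -\mathfrak{m}/3 \), while \( \sum_\ell |\Delta_\ell|^i \leq 2\mathfrak{m} \) for all \( i \geq 1 \).
  Newton's identities give
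  \[ |\Delta| = \frac1{g!} \Big| \sum_\ell \Delta_\ell \Big|^g + O( \mathfrak{m}^{g-1} ) \gg \mathfrak{m}^g. \]
  So there are \( O( x^\eps Q_0^2 \mathfrak{m}^{-g} ) \) irregular intervals, each of length at most \( 2Y/Q_0^2 \).
  Since \( K^{2g} = x^{0.3675} \) and \( Y \leq x^{0.001} \), the lemma follows.
\end{proof}

On the irregular intervals a pointwise bound is enough.
If \(\alpha\) lies in a minor interval, then \( |\alpha - a/q| \leq q^{-2} \) for the endpoint with the smaller denominator, and \( Q_0/Y \leq q \leq Q_0 \).
We write \( n = n_1 n_2 n_3 \) and sum over the largest of the three variables first.
By \cite[Lemma 13.7]{IK04},
\[ S(\alpha) \ll x^\eps \sum_{m \leq (2x)^{2/3}} \min\Big( \frac xm, \frac1{ \|m\alpha\| } \Big) \ll x^\eps \Big( x^{\frac23} + \frac xq + q \Big) \ll x^{\frac23 + \eps}. \]
By Lemma \ref{lem:irregular}, the irregular intervals contribute \( O(x^{0.98}) \), which is acceptable.

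If \(\alpha\) lies in a regular interval, there are at least \( \mathfrak{m}/2 \) pairs \( (\ell, a/q) \), with \( a/q \) of the form \eqref{eq:mediant}, such that \( \ell \mid q \) and \( |\alpha - a/q| \leq T/x \).
The regular intervals thus contribute at most
\begin{equation} \label{eq:sampled}
  \frac2{\mathfrak{m}} \sum_{\ell \in \cL} \ \sum_{ \substack{ Q/4 < q \leq Q \\ \ell \mid q } } \ \sumst_{a \bmod q} \int_{|\beta| \leq T/x} \Big| S\Big( \frac aq + \beta \Big) \Big|^2 \Big| P\Big( \frac aq + \beta \Big) \Big|^2 d\beta.
\end{equation}

\subsection{Application of the Voronoi formula}

For \( |\beta| \leq T/x \), Taylor's formula and Cauchy--Schwarz give
\[ |P(\alpha + \beta)|^2 \ll \sum_{i \geq 0} \frac{ (2\pi)^i }{i!} |P_i(\alpha)|^2, \]
where \(P_i\) is the admissible polynomial with coefficients \( \zeta_h ( (h-h_0) T/x )^i \).
So we may replace \( P(a/q + \beta) \) by \( P(a/q) \) in \eqref{eq:sampled}.
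Each \(q\) occurs for \( O(1) \) primes \(\ell\), and by \eqref{eq:Mq} the polar terms \( M_q(\beta) \) contribute \( O( x^{1+\eps}/K^2 ) \).
To the rest we apply Lemma \ref{lem:voronoi} with
\[ U := T, \qquad N := x^{\eps-1} (QT)^3 \ll x^\eps Y^2 L^{37/20} R. \]
The two signs give sums of the same shape, as we may replace \(\cH\) by \(-\cH\).
Since \( TQ^2 \leq 16 K^2 Y^2 x \), Proposition \ref{prop:main} will follow once we have shown that, uniformly in \(\theta\) and in admissible \(P\),
\begin{equation} \label{eq:goal}
  \sum_{\ell \in \cL} \ \sum_{ \substack{ Q/4 < q \leq Q \\ \ell \mid q } } \ \sum_{n \mid q} \ \sumst_{a \bmod q} \Big| P\Big( \frac aq \Big) \Big|^2 \cB(a,q;n,\theta) \ll \frac{ x^\eps Q^2 }{Y^3}.
\end{equation}

We first remove some terms.
Put \( W := Y^6 \).
By Lemma \ref{lem:trivial} with \( f = 1 \), the terms with \( n > W \) contribute \( O( x^\eps Q^2/W ) \).
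Next we sum the same lemma over all powerful numbers \( f \in (W, Q] \).
This shows that the moduli whose powerful part exceeds \(W\) contribute
\[ \ll x^\eps \big( Q^2 W^{-\frac12} + Q^{\frac12} N \big) \ll x^\eps Q^2 Y^{-3}. \]
Finally we split the sums over \(m\) in \(\cB\) at \( m = T \).
By Weil's bound, the part of \(\cB\) with \( m \leq T \) is \( O(x^\eps T) \).
By \eqref{eq:Pmean} it contributes \( O( x^\eps T ( Q^2/H + Q ) ) \).
All these bounds are acceptable.

In the remaining terms, let \(t\) be the largest divisor of \(q\) composed of primes which divide \(n\) or the powerful part of \(q\).
Then \( n \mid t \) and \( t \leq W^2 < L \).
We can write \( q = \ell r t \) with pairwise coprime factors, where \(r\) is squarefree and
\[ N/J \leq R/(8W^2) \leq r \leq R. \]
By twisted multiplicativity,
\[ S\Big( \bar a, m; \frac qn \Big) = S( \bar a', m; \ell r ) \, S\Big( \bar v, m; \frac tn \Big), \]
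where \( a' \equiv a (t/n)^2 \bmod \ell r \) and \( v \equiv a (\ell r)^2 \bmod t \).
We fix the triple \( (n, t, v) \), for which there are at most \(W^5\) choices.
The numbers
\[ \gamma_m := \frac{ A(n,m) }{ (mt)^{1/2} } S\Big( \bar v, m; \frac tn \Big) \qquad (T < m \leq N/n^2) \]
then depend neither on \(\ell\) nor on \(r\), and \( \gamma_m \ll x^\eps m^{-1/2} \) by Weil's bound.
Their square sum is \( O(x^\eps) \), and their square sum over a single interval \( I_\nu(\theta) \) is \( O(x^\eps/T) \).
Moreover, the factorization
\[ e\Big( \frac{ha}q \Big) = e\Big( \frac{ h a \bar t }{\ell r} \Big) e\Big( \frac{ h a \overline{\ell r} }{t} \Big) \]
shows that \( P(a/q) = P_{\ell,r}( u a'/(\ell r) ) \), where \( P_{\ell,r} \) is admissible and \(u\) is a unit mod \( \ell r \), both independent of \(a'\).
As \( W^5 T^{-1/\kappa} = Y^{-70} \), the bound \eqref{eq:goal} is a consequence of the next proposition.

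\begin{prop} \label{prop:core}
  Let \( I_\nu \) be disjoint non-empty sets of positive integers up to \(N\), and let \( \gamma_m \) be complex numbers with
  \[ \sum_m |\gamma_m|^2 \leq 1 \qquad \text{and} \qquad \sum_{m \in I_\nu} |\gamma_m|^2 \leq \frac1T \quad \text{for all } \nu. \]
  Let \(r\) run over the squarefree numbers in \( [N/J, R] \), and \(\ell\) over the primes in \(\cL\) not dividing \(r\).
  For each pair let \( P_{\ell,r} \) be admissible, and let \( u = u_{\ell,r} \) be coprime to \( \ell r \).
  Then
  \[ \sum_{r, \ell} \frac1{\ell r} \ \sumst_{a \bmod \ell r} \Big| P_{\ell,r}\Big( \frac{ua}{\ell r} \Big) \Big|^2 \sum_\nu \Big| \sum_{m \in I_\nu} \gamma_m S(\bar a, m; \ell r) \Big|^2 \ll x^\eps Q^2 T^{-1/\kappa}. \]
\end{prop}

\subsection{Reduction to a quadratic form}

We begin the proof of Proposition \ref{prop:core} by fixing \(r\) and \(\ell\).
By positivity,
\[ \Big| P_{\ell,r}\Big( \frac{ua}{\ell r} \Big) \Big|^2 \leq \sum_{i \bmod \ell} \Big| P_{\ell,r}\Big( \frac{ua}{\ell r} + \frac i\ell \Big) \Big|^2 = \frac{\ell}{H^2} \sum_{h \equiv h' \bmod \ell} \zeta_h \bar\zeta_{h'} \, e\Big( \frac{ua}r \cdot \frac{h-h'}\ell \Big). \]
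The right hand side is non-negative and depends only on \( a \bmod r \).
Put
\[ F_\nu(\alpha) := \sum_{m \in I_\nu} \gamma_m e(m\alpha). \]
Opening the Kloosterman sum and using the Chinese remainder theorem, we have
\[ \sum_{m \in I_\nu} \gamma_m S(\bar a, m; \ell r) = \sumst_{y \bmod \ell} e\Big( \frac{ \bar a \bar r^2 \bar y }{\ell} \Big) \sumst_{z \bmod r} F_\nu\Big( \frac y\ell + \frac zr \Big) e\Big( \frac{ \bar a \bar\ell^2 \bar z }{r} \Big). \]
We extend the sum over \( \bar a \bmod \ell \) to all residue classes.
By orthogonality, this moves the sum over \(y\) outside the square and cancels the factor \( 1/\ell \).

For \( 0 \leq \xi \leq 1 \), define \( \ff_{\nu,\xi} \in \mathbb{C}^{\ZZ/r\ZZ} \) by
\[ \ff_{\nu,\xi}(z) := F_\nu\Big( \frac{z + \xi}r \Big). \]
Write \( ry = j + \ell s \) with \( 1 \leq j < \ell \).
Then \( s \equiv -j\bar\ell \bmod r \) and \( F_\nu( y/\ell + z/r ) = \ff_{\nu, j/\ell}(z+s) \).
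With \( b \equiv -\bar a \bar\ell^2 \bmod r \), the sum over \(z\) above is \( r^{1/2} \langle \ff_{\nu, j/\ell}, \ee_{s,b} \rangle \).
The pair \( (r, \ell) \) therefore contributes at most
\[ \sum_{j=1}^{\ell-1} \sum_\nu \big\langle \Pi_{j,\ell} \, \ff_{\nu, j/\ell}, \ff_{\nu, j/\ell} \big\rangle, \]
where
\begin{equation} \label{eq:Pi}
  \Pi_{j,\ell} := \frac{\ell}{H^2} \sum_{h \equiv h' \bmod \ell} \zeta_h \bar\zeta_{h'} \, V_{-j\bar\ell}\Big( -u \bar\ell^2 \, \frac{h-h'}\ell \Big).
\end{equation}
This matrix is a combination of the \( \ee_{s,b} \ee_{s,b}^\ast \) with non-negative coefficients, so it is positive semidefinite.
We set \( \Pi_{j,\ell} := 0 \) if \( \ell \mid r \).

Now we divide \( [0,1) \) into \(J\) intervals of equal length.
Let \( \cF(\xi) \) be the set of fractions \( j/\ell \), with \( \ell \in \cL \), which lie in the same interval as \(\xi\).
This set does not depend on \(r\).
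Since the fractions are spaced by at least \( 1/(4L^2) \), we have
\[ |\cF(\xi)| \ll D := L^{1/10}. \]
Put \( \Pi_\xi := \sum_{j/\ell \in \cF(\xi)} \Pi_{j,\ell} \).
We apply Sobolev's inequality to the function \( \xi \mapsto \Pi_{j,\ell}^{1/2} \ff_{\nu,\xi} \) on the interval containing \( j/\ell \), and sum over \( j/\ell \).
The total contribution of \(r\) is then
\[ \ll J \int_0^1 \sum_\nu \Big( \langle \Pi_\xi \ff_{\nu,\xi}, \ff_{\nu,\xi} \rangle + J^{-2} \langle \Pi_\xi \, \partial_\xi \ff_{\nu,\xi}, \partial_\xi \ff_{\nu,\xi} \rangle \Big) d\xi. \]
The vector \( J^{-1} \partial_\xi \ff_{\nu,\xi} \) is \( 2\pi i N/(rJ) \ll 1 \) times the vector formed with the coefficients \( \gamma_m m/N \), and these satisfy the same hypotheses as the \( \gamma_m \).
As \( JDR^2 \ll Q^2 \), it is enough to prove that
\begin{equation} \label{eq:form}
  \sum_r \int_0^1 \sum_\nu \langle \Pi_\xi \ff_{\nu,\xi}, \ff_{\nu,\xi} \rangle \, d\xi \ll x^\eps D R^2 T^{-1/\kappa}.
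\end{equation}

\subsection{Auxiliary estimates}

Let \( F := ( \sum_\nu |F_\nu|^2 )^{1/2} \), so that \( \int_0^1 F^2 \leq 1 \).
We have
\begin{equation} \label{eq:mass}
  \int_0^1 \sum_\nu \| \ff_{\nu,\xi} \|^2 \, d\xi \leq r \qquad \text{and} \qquad \sum_\nu \| \ff_{\nu,\xi} \|^2 \leq r + N \leq 2rJ,
\end{equation}
the second bound coming from the large sieve.
To separate the large values of \(F\), we put
\[ \phi := \min\big( 1, R^{3/8}/F \big), \qquad F_\nu^\flat := \phi F_\nu, \qquad F_\nu^\sharp := (1-\phi) F_\nu, \]
and decompose \( \ff_{\nu,\xi} = \ff^\flat_{\nu,\xi} + \ff^\sharp_{\nu,\xi} \) accordingly.
Since \( \Pi_\xi \) is positive semidefinite, the two parts can be treated separately in \eqref{eq:form}.

Write \( \Pi_\xi = \Pi_\xi^0 + \Pi_\xi^1 \), where \( \Pi_\xi^0 \) collects the terms with \( h = h' \) in \eqref{eq:Pi}.
Both matrices are Hermitian.
The first has norm \( O(DL/H) \), so by \eqref{eq:mass} it contributes \( O(DR^2/L) \) to \eqref{eq:form}.
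The second is a combination of matrices \( V_s(c) \), indexed by the triples \( (j/\ell, h, h') \), with coefficients bounded by \( \ell/H^2 \).
By \eqref{eq:goodprimes}, these bounds add up to \( O(\log L) \) for each fraction \( j/\ell \).

By \eqref{eq:mass}, for given \(r\) and \(\xi\) all the vectors \( \ff^\sharp_{\nu,\xi} \) are supported on a set of at most \( 2rJR^{-3/4} \) points.
Together with \eqref{eq:entries}, this gives for each matrix occurring in \( \Pi_\xi^1 \)
\[ \sum_\nu \big| \langle V_s(c) \ff^\sharp_{\nu,\xi}, \ff^\sharp_{\nu,\xi} \rangle \big| \ll x^\eps (h-h', r)^{\frac12} \, r^{\frac32} J^2 R^{-\frac34}. \]
Summing over \(r\), we see that these terms contribute \( O( x^\eps D J^2 R^{7/4} ) \) to \eqref{eq:form}, which is acceptable.

What is left is
\begin{equation} \label{eq:left}
  \sum_r \int_0^1 \tr\big( \Pi_\xi^1 \rho_\xi \big) \, d\xi, \qquad \text{where} \quad \rho_\xi := \sum_\nu \ff^\flat_{\nu,\xi} \big( \ff^\flat_{\nu,\xi} \big)^\ast.
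\end{equation}
The next lemma expresses that the vectors \( \ff^\flat_{\nu,\xi} \) are almost orthogonal on average.

\begin{lemma} \label{lem:rho}
  We have
  \[ \sum_r \int_0^1 \tr \rho_\xi \, d\xi \leq R^2 \qquad \text{and} \qquad \sum_r \int_0^1 \tr \rho_\xi^2 \, d\xi \ll \frac{R^3}T. \]
\end{lemma}

\begin{proof}
  The first bound follows from \eqref{eq:mass}.
  For the second, let \( \Phi_{\nu\nu'} := F_\nu^\flat \overline{ F_{\nu'}^\flat } \), which does not depend on \(r\).
  In terms of its Fourier coefficients,
  \[ \langle \ff^\flat_{\nu,\xi}, \ff^\flat_{\nu',\xi} \rangle = r \sum_{m \in \ZZ} \hat\Phi_{\nu\nu'}(rm) e(m\xi). \]
  By Parseval's identity, the sum in question is therefore at most
  \[ R^3 \sum_{\nu,\nu'} |\hat\Phi_{\nu\nu'}(0)|^2 + R^2 \sum_{m \neq 0} d(|m|) \sum_{\nu,\nu'} |\hat\Phi_{\nu\nu'}(m)|^2. \]
  The numbers \( \hat\Phi_{\nu\nu'}(0) \) form the Gram matrix of the functions \( F_\nu^\flat \).
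  As \( 0 \leq \phi \leq 1 \), it is bounded as a Hermitian form by the Gram matrix of the \( F_\nu \).
  The latter is diagonal, with entries at most \( 1/T \) and trace at most \(1\).
  So the first term is at most \( R^3/T \).

  In the second term, note that each \( \Phi_{\nu\nu'} \) has Lipschitz constant \( x^{O(1)} \), and that there are at most \(N^2\) of these functions.
  Hence the frequencies \( |m| > x^C \) are negligible for a suitable constant \(C\), and for the others \( d(|m|) \ll x^\eps \).
  Finally,
  \[ \sum_m \sum_{\nu,\nu'} |\hat\Phi_{\nu\nu'}(m)|^2 = \int_0^1 (\phi F)^4 \leq R^{\frac34} \int_0^1 F^2 \leq R^{\frac34}, \]
  and \( x^\eps R^{11/4} \ll R^3/T \).
\end{proof}

\subsection{Application of the trace estimate}

We can now bound a high moment of the eigenvalues of \( \Pi_\xi^1 \).

\begin{lemma} \label{lem:moment}
  Uniformly in \(\xi\), we have
  \[ \sum_r \tr\big( \Pi_\xi^1 \big)^\kappa \ll x^\eps R D^\kappa. \]
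\end{lemma}

\begin{proof}
  We expand the power.
  This gives a sum over \(\kappa\)-tuples of fractions \( j_i/\ell_i \in \cF(\xi) \) and of pairs \( h_i \neq h_i' \) with \( h_i \equiv h_i' \bmod \ell_i \).
  Each term is a coefficient of size at most \( \prod_i (\ell_i/H^2) \) times
  \begin{equation} \label{eq:word}
    \tr\big( V_{s_1}(c_1) \cdots V_{s_\kappa}(c_\kappa) \big),
  \end{equation}
  where \( s_i \equiv -j_i \bar\ell_i \bmod r \), and where \(c_i\) is a unit multiple of \( h_i - h_i' \) mod \(r\).
  For a given tuple of fractions, the bounds for the coefficients add up to \( O(x^\eps) \) by \eqref{eq:goodprimes}.
  Terms in which some \( \ell_i \) divides \(r\) vanish.

  Suppose first that there are two cyclically adjacent positions whose fractions each occur only once in the tuple.
  By cyclicity of the trace, we may assume that these are the positions \(1\) and \(2\).
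  The integer
  \[ \Theta := 2 \prod_{i=1}^\kappa (h_i - h_i') \prod_{i=1}^2 \prod_{i' \neq i} ( j_i \ell_{i'} - j_{i'} \ell_i ) \]
  is non-zero, of size \( x^{O(1)} \), and independent of \(r\).
  The trace \eqref{eq:word} is a product of local traces over the primes \( p \mid r \).
  If \( p \nmid \Theta \), the local trace is \( O(1) \) by Theorem \ref{thm:trace}.
  Otherwise it is at most \(p\) in absolute value.
  So \eqref{eq:word} is \( O( x^\eps (r, \Theta) ) \), and its sum over \(r\) is \( O(x^\eps R) \).
  There are \( O(D^\kappa) \) tuples of fractions, so these terms satisfy the stated bound.

  In any other tuple, at most \( \kappa/2 \) positions carry a fraction which occurs only once.
  The tuple then contains at most \( 3\kappa/4 \) distinct fractions, so there are \( O(D^{3\kappa/4}) \) such tuples.
  For these we bound \eqref{eq:word} trivially by \( r \leq x \leq D^{\kappa/4} \).
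\end{proof}

Since \(\kappa\) is even, H\"older's inequality for Schatten norms, followed by interpolation between the Schatten norms of exponents \(1\) and \(2\), gives
\[ \big| \tr( \Pi_\xi^1 \rho_\xi ) \big| \leq \Big( \tr\big( \Pi_\xi^1 \big)^\kappa \Big)^{\frac1\kappa} \big( \tr \rho_\xi \big)^{1 - \frac2\kappa} \big( \tr \rho_\xi^2 \big)^{\frac1\kappa}. \]
We apply H\"older's inequality once more, in \(r\) and \(\xi\).
By Lemmas \ref{lem:rho} and \ref{lem:moment}, the expression \eqref{eq:left} is
\[ \ll x^\eps \big( R D^\kappa \big)^{\frac1\kappa} \big( R^2 \big)^{1-\frac2\kappa} \Big( \frac{R^3}T \Big)^{\frac1\kappa} = x^\eps D R^2 T^{-1/\kappa}. \]
This is \eqref{eq:form}.
Propositions \ref{prop:core} and \ref{prop:main} follow, and with them Theorem \ref{thm:general}.

\subsection{The main terms}

It remains to deduce Theorems \ref{thm:divisor} and \ref{thm:primes}, where we may assume that \( \eta \leq 1 \).
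Let \(b\) be the restriction of \(d_k\) or of \(\Lambda\) to \( [1, 2x] \), so that \( \|b\|_2 \ll x^{1/2+\eps} \).
Let \(\delta\) be as in Theorem \ref{thm:general}.
Then fewer than \( x^\eta \) shifts \( 1 \leq h \leq x \) can satisfy
\[ \Big| \sum_{n \leq x} \big( d_3(n) - d_3^\sharp(n) \big) b(n+h) \Big| > x^{1-\delta/2}, \]
since otherwise we could apply the theorem to the set of these shifts.
So we only have to evaluate the correlations of \( d_3^\sharp \), which we do for every \( 1 \leq h \leq x \).

For the divisor function we have
\[ \sum_{n \leq x} d_3^\sharp(n) d_k(n+h) = \sum_{q \leq Z} \ \sumst_{a \bmod q} e\Big( -\frac{ah}q \Big) \sum_{n \leq x} \lambda_{3,q}(n) d_k(n+h) e\Big( \frac{a(n+h)}q \Big). \]
By \eqref{eq:lambda}, \eqref{eq:perron} and partial summation, this equals
\[ \sum_{q \leq Z} c_q(h) \int_1^x \lambda_{3,q}(y) \lambda_{k,q}(y+h) \, dy + O\big( Z^{C+2} x^{1-c+\eps} \big). \]
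We choose \( \sigma = \sigma(k) \) so small that \( Z^{C+2} \leq x^{c/2} \).
Extending the sum to all \(q\) costs
\begin{equation} \label{eq:tail}
  \ll x^{1+\eps} \sum_{q > Z} \frac{ (q,h) }{ q^{2-\eps} } \ll \frac{ x^{1+\eps} }{Z},
\end{equation}
and Theorem \ref{thm:divisor} follows.

For the von Mangoldt function we take \( \sigma = 1/10 \) and insert \( c_q(n) = \sum_{f \mid (q,n)} f \mu(q/f) \).
Let
\[ \mathcal{E}(f) := 1 + \max_{y \leq 2x} \ \max_{a \bmod f} \bigg| \sum_{ \substack{ m \leq y \\ m \equiv a \bmod f } } \Lambda(m) - \mathbf{1}_{(a,f)=1} \frac{y}{\varphi(f)} \bigg|. \]
Partial summation and \eqref{eq:lambda} give, with a suitable constant \(C\),
\begin{multline*}
  \sum_{n \leq x} d_3^\sharp(n) \Lambda(n+h) = \sum_{q \leq Z} \bigg( \sum_{ \substack{ f \mid q \\ (f,h) = 1 } } \frac{ f \mu(q/f) }{ \varphi(f) } \bigg) \int_1^x \lambda_{3,q}(y) \, dy \\
    + O\Big( (\log x)^C \sum_{f \leq Z} d(f)^C \mathcal{E}(f) \Big).
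\end{multline*}
The error is \( O( x (\log x)^{-A} ) \) by Cauchy--Schwarz, the trivial bound \( \mathcal{E}(f) \ll x (\log x)/f \), and the Bombieri--Vinogradov theorem.
The sum over \(f\) in the main term is multiplicative in \(q\), and a check at prime powers shows that it equals \( \mu(q) c_q(h)/\varphi(q) \).
We complete the sum over \(q\) as in \eqref{eq:tail}, and this proves Theorem \ref{thm:primes}.

\end{document}
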